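\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\half}{\tfrac12}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
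\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Ring class twists over real quadratic fields]{Nonvanishing of ring class twists of $\GL_{2n}$ $L$-functions over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of totally real fields, and let $\pi$ be a self-dual regular algebraic cuspidal representation of $\GL_{2n}(\A_F)$ whose ramified places split in $E$. Under hypotheses at the prime $2$, and granting Leopoldt's conjecture (a proof of which has recently been announced), we show that $L(\frac12,\pi_E\otimes\chi)\neq0$ for infinitely many ring class characters $\chi$ of $E$. These are the central values attached to twisted linear periods. The rank $n$ is arbitrary, and no $L$-value is assumed to be nonzero at the outset.
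\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of number fields, with quadratic character $\eta$. By a \emph{ring class character} of $E$ we mean a character of finite order of $\A_E^\times/E^\times\A_F^\times$. Let $\pi$ be a cuspidal automorphic representation of $\GL_{2n}(\A_F)$ of symplectic type, and let $\pi_E$ be its base change to $E$. Given a ring class character $\chi$ and an inner form of $\GL_{2n}$ containing $E^\times$, the integral of a cusp form against $\chi$ over the centralizer of $E^\times$ is called a twisted linear period.

Two kinds of conditions govern these periods. The local one is the epsilon dichotomy of Prasad and Takloo-Bighash \cite{PTB}, studied for general $\chi$ by Xue and Yan \cite{XY}; see also \cite{Mat}. The global one, predicted by Guo--Jacquet \cite{Guo} and Xue--Zhang \cite{XZ}, is that $L(\frac12,\pi_E\otimes\chi)\neq0$. For trivial $\chi$ the precise criterion is a theorem of Matringe, Offen and Yang \cite{MOY}. This leaves the question of whether, for given $\pi$ and $E$, the global condition is ever met. The usual expectation is that root numbers are the only obstacle.

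\begin{conjecture}\label{conj}
If $\varepsilon(\pi_E\otimes\chi)=1$ for infinitely many ring class characters $\chi$, then $L(\frac12,\pi_E\otimes\chi)\neq0$ for infinitely many of them.
\end{conjecture}

For $n=1$, nonvanishing twists are supplied by Waldspurger's theorem \cite{Wal} and Fourier expansion along the torus. There is no such expansion for larger $n$. The main difficulty in the converse part of \cite{XY} is to produce one nonzero value $L(\frac12,\pi_E\otimes\chi)$, with $E/F$ split at infinity, and this is done there by varying $\pi$. For fixed $\pi$, analytic methods have produced nonvanishing character twists in small degree; see \cite{Luo, RY} for Dirichlet twists on $\GL_3$ and $\GL_4$. The $p$-adic methods of \cite{AG, DJR, KN} propagate a value already known to be nonzero. In \cite{AG, DJR} this is a noncentral critical value, reached through a $\Z_p$-extension. The ring class fields of a real quadratic field contain no $\Z_p$-extension.

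In this paper we treat Conjecture~\ref{conj} for totally real $E$ and all $n$. Let $\pi$ be self-dual and regular algebraic. Fix an isomorphism $\iota:\overline\Q_2\cong\C$, and let $V$ be the associated $2$-adic representation of $G_F$, normalized to have weight $-1$. We make the following assumptions.
\begin{itemize}
\item[(H1)] The field $E$ is totally real, the prime $2$ splits completely in $E$, and every place at which $\pi$ is ramified splits in $E/F$.
\item[(H2)] The restriction of $V$ to every open subgroup of $G_F$ is absolutely irreducible.
\item[(H3)] At each $v\mid2$, $V$ satisfies the Panchishkin condition (P) of Section~\ref{ss-local}.
\end{itemize}
Under (H1) all the root numbers $\varepsilon(\pi_E\otimes\chi)$ equal $1$. Assumption (H3) holds, for example, if each $\pi_v$ with $v\mid 2$ is unramified with distinct Satake parameters.

\begin{theorem}\label{thm-main}
Assume \textup{(H1)--(H3)}, and assume Leopoldt's conjecture at $2$ for the totally real abelian extensions of $E$. Then for every sufficiently large $k$ there are infinitely many ring class characters $\chi$ of $E$ of order $2^k$ such that
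\[
L(\half,\pi_E\otimes\chi)\neq0 .
\]
\end{theorem}

A proof of Leopoldt's conjecture has recently been announced by OpenAI; see the footnote in \cite[\S2]{Ann}. We have not examined that proof, so we keep the conjecture as a stated hypothesis. It is used only in the last step of Section~\ref{s-converse}.

\begin{corollary}\label{cor-sym}
Let $f$ be a non-CM newform of even weight, odd level $N$ and trivial character, with rational Fourier coefficients. Let $E$ be a real quadratic field in which all primes dividing $2N$ split, and assume Leopoldt's conjecture as above. Then for every $n\geq1$ the conclusion of Theorem~\ref{thm-main} holds for $\pi=\Sym^{2n-1}f$.
\end{corollary}

This applies to Ramanujan's $\Delta$. It also applies to every non-CM elliptic curve over $\Q$ of odd conductor, where the center is the only critical point. The next corollary gives, for a prescribed $\pi$, the pair of periods on the split side of the relative trace formula of \cite{XZ}; compare \cite[Proposition 6.1]{XY}.

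\begin{corollary}\label{cor-period}
For the characters $\chi$ of Theorem~\ref{thm-main}, the representation $\pi_E$ has a nonzero period over $\GL_n(\A_E)\times\GL_n(\A_E)$ against $\chi(\det h_1\overline{h_2})$, and a nonzero period over $\GL_{2n}(\A_F)$ against $\eta\circ\det$.
\end{corollary}

Theorem~\ref{thm-main} is deduced from two results. The first is unconditional and concerns Bloch--Kato Selmer groups.

\begin{theorem}[see Theorem~\ref{thm-selmer}]\label{thm-intro-selmer}
Assume \textup{(H1)} and \textup{(H2)}. For every sufficiently large $k$ there are infinitely many ring class characters $\chi$ of order $2^k$ with $H^1_f(E,V\otimes\chi)=0$.
\end{theorem}

The idea of removing Selmer classes by twisting at well chosen primes is due to Mazur and Rubin \cite{MR}. Their method needs a large residual image, which is not available at the prime $2$. We work in characteristic zero instead, and choose the ramified prime so that a tame height pairing of the kind introduced by Mazur and Tate \cite{MT} (see also \cite{BD}) is nondegenerate. For ring class characters this requires a Selmer group of even dimension. We prove the necessary case of the $2$-parity conjecture in Appendix~\ref{app}, building on ideas of Kramer \cite{Kra}, Poonen--Rains \cite{PR} and Morgan \cite{Mor}.

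The second result is a converse theorem in rank zero.

\begin{theorem}[see Theorem~\ref{thm-converse}]\label{thm-intro-converse}
Let $K$ be a CM field and let $\Pi$ be a cuspidal representation of $\GL_{2n}(\A_K)$ satisfying conditions \textup{(a)--(c)} of Section~\ref{s-auto}. Assume Leopoldt's conjecture for $K$ at $2$. If $H^1_f(K,V(\Pi))=0$, then $L(\frac12,\Pi)\neq0$.
\end{theorem}

If the central value vanishes, a certain theta lift to $\mathrm U(n+1,n+1)$ is cuspidal. We deform it $2$-adically and obtain a Selmer class. This strategy is due to Bella\"iche--Chenevier \cite{BC04, BC09} and Skinner--Urban \cite{SU}, whose arguments over imaginary quadratic fields use the finiteness of the unit group. Our lift has singular weight, and we use this to show that any unit which appears is locally trivial above $2$. Combining Selmer groups with a converse theorem to get nonvanishing is a familiar method for elliptic curves; see for instance \cite{BT}.

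The prime $2$ is what connects the two results. A ring class character $\chi$ of a totally real field becomes conjugate self-dual over a CM field $K$ only when $\chi^2$ becomes trivial. The $L$-function of $\pi_K\otimes\chi$ then contains the twists of $\pi_E$ by all odd powers of $\chi$. If $\chi$ has order $2^k$, these powers all have order $2^k$, and the $2$-adic Selmer groups can be made to vanish for all of them at once.

We do not prove Conjecture~\ref{conj} in full. In particular, nonsplit ramified places of $\pi$ would require a local comparison of Selmer parities with root numbers. We also do not prove that the twisted linear period on the inner form is nonzero, which would require the conjecture of \cite{XZ}.

Section~\ref{s-prelim} fixes notation. The Selmer groups are treated in Section~\ref{s-galois}. The theta lift and its deformation are constructed in Section~\ref{s-auto}, and the converse theorem is proved in Section~\ref{s-converse}. Section~\ref{s-global} contains the proofs of Theorem~\ref{thm-main} and its corollaries.

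\section{Preliminaries}\label{s-prelim}

Throughout, $p=2$. We let $\Phi\subset\overline\Q_p$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$ and uniformizer $\varpi$. All cochains are continuous. We identify Hecke characters of finite order with Galois characters. The cyclotomic character has Hodge--Tate weight $-1$.

\subsection{Galois representations}\label{ss-galois}
Let $M$ be a totally real or CM field, with complex conjugation $c$. Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_{2n}(\A_M)$ with $\Pi^c\cong\Pi^\vee$. Then $\Pi$ is tempered, and there is a semisimple representation $V(\Pi)$ of $G_M$ over $\Phi$ with the following properties \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}. It is de Rham above $p$, with distinct Hodge--Tate weights. At every finite place $v$, its Frobenius-semisimple Weil--Deligne representation corresponds to $\Pi_v\otimes|\det|^{1/2}$. In particular it is pure of weight $-1$. By local duality and the Euler characteristic formula, it follows that
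\begin{equation}\label{eq-localvanish}
H^i(M_v,V(\Pi)\otimes\rho)=0\qquad(i\geq0,\ v\nmid p\infty)
\end{equation}
for every representation $\rho$ with finite image. For $\pi$ as in the introduction, $V=V(\pi)$ carries a nondegenerate alternating pairing $\langle\,,\rangle:V\times V\to\Phi(1)$, by \cite[Corollary 1.3]{BC11}.

\subsection{Ring class characters}\label{ss-ring}
Let $\chi$ be a ring class character of $E$ and fix $\tau\in G_F\smallsetminus G_E$. The representation $\Ind\chi$ of $G_F$ has a basis in which $G_E$ acts by $\diag(\chi,\chi^{-1})$ and $\tau$ exchanges the two vectors. We write elements of $V\otimes\Ind\chi$ as pairs $y=(y_1,y_2)$, and put
\begin{equation}\label{eq-forms}
\begin{aligned}
b(y,y')&=\langle y_1,y_2'\rangle, & J(y_1,y_2)&=(y_1,-y_2),\\
\omega(y,y')&=b(y,y')-b(y',y),\quad & \beta(y,y')&=\omega(Jy,y')=b(y,y')+b(y',y).
\end{aligned}
\end{equation}
Then $gJ=\eta(g)Jg$ for $g\in G_F$. The form $\omega$ is alternating and equivariant with values in $\Phi(1)$. The form $\beta$ is symmetric and equivariant with values in $\Phi(\eta)(1)$. Both are nondegenerate. Shapiro's lemma gives
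\[
H^1_f(F,V\otimes\Ind\chi)\cong H^1_f(E,V\otimes\chi)\cong H^1_f(E,V\otimes\chi^{-1}).
\]

Let $S$ be a finite set of places of $F$ which contains the places above $p\infty$ and those ramified in $E$, and is so large that $\cO_{E,S}$ has class number one. For $e\geq1$, let $E_e$ be obtained from $E$ by adjoining all $p^e$-th roots of all elements of $\cO_{E,S}^\times$.

\begin{lemma}\label{lem-lambda}
Let $q\notin S$ be a prime of $F$ which splits completely in $E_e$. There is a cocycle $\lambda:G_F\to(\Z/p^e)(\eta)$, unramified outside $S\cup\{q\}$, such that:
\begin{enumerate}
\item the homomorphism $\lambda|_{G_E}$ vanishes on the decomposition groups above $S$, and is surjective on the inertia groups above $q$;
\item $\zeta^\lambda$ is a ring class character for every $p^e$-th root of unity $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak q$ be a prime of $E$ above $q$. Divide the idele class group of $E$ by $E_w^\times$ for the places $w$ above $S$, and by the local units at all other $w\neq\mathfrak q$. The result is the quotient of $\cO_{E_\mathfrak q}^\times$ by the $S$-units. By the assumption on $q$, it admits a surjection $\lambda'$ onto $\Z/p^e$. Put $\lambda(a)=\lambda'(a/\overline a)$. This is trivial on $\A_F^\times$ and satisfies (1). As a character of $G_E$ it satisfies $\lambda(\tau h\tau^{-1})=-\lambda(h)$ and $\lambda(\tau^2)=0$. Hence the formula $\lambda(h\tau)=\lambda(h)$ extends it to a cocycle on $G_F$.
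\end{proof}

\subsection{Representations of $G_{\Q_p}$}\label{ss-local}
Let $V$ be a de Rham representation of $G_{\Q_p}$ of dimension $2n$, with distinct weights and with $V\cong V^*(1)$. Its weights satisfy
\[
h_1<\dots<h_n<0\leq h_{n+1}<\dots<h_{2n},\qquad h_{2n+1-i}=-1-h_i .
\]
The Panchishkin condition that we use is the following.
\begin{itemize}
\item[(P)] $V$ is semistable, $1$ is not an eigenvalue of $\varphi$ on $D=D_{\mathrm{st}}(V)$, and $D=D^+\oplus\Fil^0D$ for some $N$-stable subspace $D^+$ which is a sum of generalized eigenspaces of $\varphi$.
\end{itemize}
By duality, $p^{-1}$ is then not an eigenvalue either. If $V$ is crystalline and pure with distinct Frobenius eigenvalues, then (P) holds, because any basis of $D$ contains a basis of a complement of $\Fil^0D$.

Let $\cR$ be the Robba ring over $\Phi$, with its usual element $t$. We write $\cD(W)$ for the $(\varphi,\Gamma)$-module of a representation $W$; see \cite[Chapter 2]{BC09}. For $\kappa\in\Z$ and $\phi\in\Phi^\times$, let $\delta(\kappa,\phi)$ be the character $u\mapsto u^{-\kappa}\phi^{v_p(u)}$ of $\Q_p^\times$. The module $\cR(\delta(\kappa,\phi))$ is crystalline, with weight $\kappa$ and Frobenius eigenvalue $\phi$. Its nonzero submodules are
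\[
t^a\cR(\delta(\kappa,\phi))\cong\cR(\delta(\kappa-a,\phi)),\qquad a\geq0 .
\]
After inverting $t$, two such modules are isomorphic exactly when they have the same $\phi$. Let $h(\Delta)$ denote the sum of the weights of a module $\Delta$ with integral weights. Taking determinants, we see that for a submodule $\Delta'\subset\Delta$ of full rank,
\begin{equation}\label{eq-degree}
h(\Delta')\leq h(\Delta),\quad\text{with equality only if }\Delta'=\Delta .
\end{equation}

Assume (P). Saturated submodules of $\cD(V)$ correspond to $(\varphi,N)$-stable subspaces of $D$ \cite{Ber}. Let $\cD^+$ correspond to $D^+$. Its weights are $h_1,\dots,h_n$. Since $1$ and $p^{-1}$ are not Frobenius eigenvalues, $H^0(\cD^+)=H^2(\cD^+)=0$, and so $\dim H^1(\cD^+)=n$. Since $\Fil^0D^+=0$, the subspace $H^1_f(\cD^+)$ also has dimension $n$ \cite[\S1.4]{Ben}. Therefore
\begin{equation}\label{eq-panch}
\text{the image of }H^1(\cD^+)\to H^1(\Q_p,V)\text{ lies in }H^1_f(\Q_p,V).
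\end{equation}

\section{The Galois side: vanishing of Selmer groups}\label{s-galois}

In this section we assume (H1) and (H2), and prove the following.

\begin{theorem}\label{thm-selmer}
Let $\Xi$ be a finite nonempty set of ring class characters $\xi$ of $2$-power order, unramified at the nonsplit places, with $\xi^2\neq1$. Let $L/F$ be a finite extension. For every sufficiently large $k$ there are infinitely many primes $q$ of $F$, of degree one and split completely in $LE$, for which there is a ring class character $\theta$ of order $2^k$ such that:
\begin{enumerate}
\item $\theta$ is trivial at the places above $2\infty$, totally ramified above $q$, and unramified elsewhere;
\item $H^1_f(E,V\otimes\xi\theta^j)=0$ for all $\xi\in\Xi$ and all odd $j$.
\end{enumerate}
\end{theorem}

Lemma~\ref{lem-lambda} with $e=2$ provides a character $\xi$ of this kind, so Theorem~\ref{thm-intro-selmer} follows.

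\subsection{The choice of primes}
We may assume that no two elements of $\Xi$ are inverse to each other. We may also assume that $L/F$ is Galois and contains $E$ and the fields cut out by the $\xi$. Choose $S$ as in Section~\ref{ss-ring}, containing the places ramified in $L$ or for $V$. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Put
\[
\bV=\bigoplus_{\xi\in\Xi}\bV_\xi,\qquad \bV_\xi=V\otimes\Ind\xi .
\]
By (H2), $V|_{G_E}$ is not isomorphic to any of its nontrivial twists of finite order. So the $\bV_\xi$ are absolutely irreducible and pairwise nonisomorphic. We extend $\omega$, $\beta$ and $J$ to the orthogonal sum $\bV$. Let $\bT\subset\bV$ be the lattice obtained from a stable lattice of $V$ on which the pairing is integral.

Choose cocycles $c_1,\dots,c_d:G_S\to\bV$, each with values in a single summand $\bV_{\xi(i)}$, whose classes form a basis of $H^1_f(F,\bV)$. By Theorem~\ref{thm-parity}, each summand occurs an even number of times.

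The class of $\beta(c_i\cup c_j)$ is locally trivial. This follows from \eqref{eq-localvanish} away from $p$, and from the isotropy of $H^1_f$ above $p$. Since $H^2(G_{E,S},\Phi(1))$ injects into the sum of the local groups, there are cochains $z_{ij}:G_S\to\Phi(\eta)(1)$ with $dz_{ij}=\beta(c_i\cup c_j)$. Explicitly,
\begin{equation}\label{eq-z}
z_{ij}(gh)=z_{ij}(g)+gz_{ij}(h)-\beta(c_i(g),gc_j(h)).
\end{equation}
Let $G_\infty\subset G_S$ be the subgroup fixing all the fields $LE_e$. It acts trivially on $\Phi(\eta)(1)$. For $g\in G_\infty$ such that $g-1$ is invertible on $V$, define a $d\times d$ matrix by
\[
\Psi(g)_{ij}=z_{ij}(g)-\beta\big((g-1)^{-1}c_i(g),\,c_j(g)\big).
\]
The same formula defines a continuous function near such a $g$ in $G_S$.

\begin{lemma}\label{lem-Psi}
There is $g_1\in G_\infty$ such that $g_1-1$ is invertible on $V$ and $\det\Psi(g_1)\neq0$.
\end{lemma}

\begin{proof}
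Let $\mathfrak g$ be the Lie algebra of the image of $G_S$ in $\GL(V)$. By (H2) it is reductive, its center consists of scalars, and $\mathfrak g'=[\mathfrak g,\mathfrak g]$ acts irreducibly. Let $\Gamma_\infty$ be the image of $G_\infty$. Since $G_S/G_\infty$ is virtually solvable, the Lie algebra of $\Gamma_\infty$ contains $\mathfrak g'$.

By Sen's theorem \cite{Sen}, the Hodge--Tate operator at a place above $p$ lies in the $\C_p$-span of $\mathfrak g$. Its traceless part lies in the span of $\mathfrak g'$ and has the nonzero eigenvalues $h_i+\frac12$. So the determinant does not vanish identically on $\mathfrak g'$. Exponentiating, we find $g_0\in G_\infty$ such that $g_0-1$ is invertible on $V$.

Let $\mathcal N$ be the kernel of $G_\infty\to\Gamma_\infty$. We have $H^0(\Gamma_\infty,V)=H^1(\Gamma_\infty,V)=0$, by Whitehead's lemma and Lazard's comparison with Lie algebra cohomology \cite{Laz}. Hence $H^1(G_S/\mathcal N,\bV)=0$, and the restrictions of the $c_i$ to $\mathcal N$ are linearly independent. Consider the $G_S$-equivariant homomorphism
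\[
\mathcal N\to\bigoplus_i\bV_{\xi(i)},\qquad h\mapsto(c_i(h))_i .
\]
Its image spans the target over $\Phi$, since otherwise Schur's lemma would give a linear relation among the $c_i|_{\mathcal N}$.

The $c_i$ vanish on $[\mathcal N,\mathcal N]$. By \eqref{eq-z}, the matrix $z=(z_{ij})$ is additive on this group, and
\[
z_{ij}([h,h'])=\beta(c_i(h'),c_j(h))-\beta(c_i(h),c_j(h'))\qquad(h,h'\in\mathcal N).
\]
By bilinearity, the $\Phi$-span $\mathcal Z$ of $z([\mathcal N,\mathcal N])$ contains the matrix $(\beta(y_i',y_j)-\beta(y_i,y_j'))_{ij}$ for all choices of $y_i,y_i'\in\bV_{\xi(i)}$. Take $i\neq j$ with $\xi(i)=\xi(j)$, and let only $y_i'$ and $y_j$ be nonzero. We find that $\mathcal Z$ contains the elementary alternating matrix supported at $(i,j)$ and $(j,i)$. Each summand occurs an even number of times, so $\mathcal Z$ contains an invertible matrix.

It follows that $Z\mapsto\det(\Psi(g_0)+Z)$ is a nonzero polynomial on $\mathcal Z$. An additive subgroup is Zariski dense in its span, so this polynomial is nonzero at $z(u)$ for some $u\in[\mathcal N,\mathcal N]$. Since $\Psi(ug_0)=\Psi(g_0)+z(u)$, we can take $g_1=ug_0$.
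\end{proof}

Fix a compact open neighborhood $\mathcal U$ of $g_1$ in $G_S$ on which $|\det(g-1\mid\bV)|$ and $|\det\Psi(g)|$ are constant. Multiply all $c_i$ by a power of $p$, and all $z_{ij}$ by its square. We may then assume that:
\begin{itemize}
\item the $c_i$ and $z_{ij}$ are integral;
\item $(g-1)^{-1}c_i(g)\in\bT$ for all $g\in\mathcal U$;
\item $c_i$ is a coboundary in $\bT$ at every $v\in S$ not above $p$.
\end{itemize}

Let $\mathcal Q_e$ be the set of primes $q\notin S$ of degree one having a Frobenius element which lies in $\mathcal U$ and fixes $LE_e$. It is infinite by the Chebotarev theorem. For $q\in\mathcal Q_e$, let $\lambda$ be given by Lemma~\ref{lem-lambda}, and let $G=G_{S\cup\{q\}}$. Since $\lambda$ is surjective on inertia, we can lift the Frobenius element to an element $g_q$ of the decomposition group with $\lambda(g_q)=0$. We call a finite group \emph{bounded} if its order is bounded independently of $e$ and of $q\in\mathcal Q_e$.

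\subsection{First order deformations}
Put
\[
\cO_e=\cO/p^e,\qquad Q(X)=(1+X)^{p^e}-1,\qquad R=\cO_e[X]/(Q).
\]
For a module $A$ over $\cO[X]/(Q)$, let $g\in G$ act on $\bT\otimes A$ by $(1+X)^{\lambda(g)J}g$. Setting $1+X=\zeta$ gives the representation $\bigoplus_\xi V\otimes\Ind(\xi\zeta^\lambda)$.

Now let $A$ be an $R$-module which is finite free over $\cO_e$. At $v\mid p$ the cocycle $\lambda$ vanishes, so $H^1(F_v,\bT\otimes A)=H^1(F_v,\bT/p^e)\otimes A$. Let $\cS(A)\subset H^1(G,\bT\otimes A)$ consist of the classes which lie in the image of $H^1_f(F_v,\bT)\otimes A$ for all $v\mid p$. We record two properties.
\begin{itemize}
\item If $A'\subset A$ is a submodule and $A/A'$ is free over $\cO_e$, then $\cS(A')$ is the full preimage of $\cS(A)$.
\item The group $H^0(G,\bT\otimes A)$ is killed by $\det(g_q-1\mid\bV)$, and hence by a fixed power $p^C$.
\end{itemize}
Note that $X^2$ divides $Q$ in $\cO_e[X]$, so $R/X^2=\cO_e[X]/(X^2)$.

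\begin{lemma}\label{lem-first}
The image of $\cS(R/X^2)\to\cS(\cO_e)$ is bounded.
\end{lemma}

\begin{proof}
We first show that the classes $\sum a_ic_i$ with $a_i\in\cO_e$ form a subgroup of bounded index in $\cS(\cO_e)$. The norm of $q$ is $1$ modulo $p^e$, so $H^1(F_q,\bT/p^e)$ has order $|(\bT/p^e)^{g_q=1}|^2$, which is bounded. We may therefore restrict to classes unramified at $q$. Since $H^2(G_S,\bT)$ is finitely generated, we may further restrict to reductions of elements of $H^1(G_S,\bT)$. Such a reduction satisfies the local conditions exactly when the image of the element in
\[
P=\bigoplus_{v\mid p}H^1(F_v,\bT)/H^1_f(F_v,\bT)
\]
is divisible by $p^e$. The group of these elements contains $H^1_f(F,\bT)+p^eH^1(G_S,\bT)$. The index is at most the order of the torsion subgroup of the cokernel of $H^1(G_S,\bT)\to P$. Finally, the $c_i$ span a subgroup of finite index in $H^1_f(F,\bT)$.

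Suppose now that $c=\sum a_ic_i$ lifts to a cocycle $c+Xs$ whose class lies in $\cS(R/X^2)$. The cocycle condition says that $ds=-\lambda\cup Jc$, that is,
\[
(ds)(g,h)=-\lambda(g)\,Jg\,c(h).
\]
Fix $j$ and put $z=\sum_ia_iz_{ij}$. Then
\[
\gamma=\omega(s\cup c_j)-\lambda\cup z
\]
is a $2$-cocycle of $G$ with values in $\cO_e(1)$. The sum of its local invariants is zero, and we compute them one at a time.

Outside $S\cup\{q\}$ the class is unramified, so the invariant vanishes. Let $w$ be a place of $E$ above $v\in S$. On $G_{E_w}$ we have $\lambda=0$, so $s$ is a cocycle and $\gamma=\omega(s\cup c_j)$. This class is zero: for $v\nmid p$ because $c_j$ is a coboundary, and for $v\mid p$ because $H^1_f$ is isotropic. Hence $2\inv_v\gamma=0$.

On $G_{F_q}$ we have $c_i=dy_i$, where $y_i=(g_q-1)^{-1}c_i(g_q)\in\bT$. Put $y=\sum a_iy_i$. Then $s'=s-\lambda\cup Jy$ is a cocycle, and
\[
\gamma=\omega(s'\cup c_j)-\lambda\cup\big(z-\beta(y\cup c_j)\big).
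\]
The first term is a coboundary. The cochain $z-\beta(y\cup c_j)$ is an unramified cocycle with values in $\cO_e(1)$, and its value at $g_q$ is $\sum_ia_i\Psi(g_q)_{ij}$. Unramified classes in $H^1(F_q,\mu_{p^e})$ are Kummer classes of units, and $\lambda$ identifies the units modulo $p^e$-th powers with $\Z/p^e$. So cup product with $\lambda$ is injective on unramified classes. We conclude that
\[
2\sum_ia_i\Psi(g_q)_{ij}=0\quad\text{in }\cO_e,\text{ for all }j .
\]
Since $|\det\Psi(g_q)|$ is a nonzero constant, the group of solutions $(a_i)$ is bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-selmer}}
Write $\cS=\cS(R)$. Multiplication by $Q/X^2$ identifies $R/X^2$ with $R[X^2]$. We therefore have exact sequences of free $\cO_e$-modules
\[
0\to R/X^2\to R\to X^2R\to0,\qquad 0\to X^2R\to R\to R/X^2\to0 .
\]
They show that the cokernel of $\cS(R/X^2)\to\cS[X^2]$ is a subquotient of $H^0(G,\bT\otimes R/X^2)$, and so is bounded. The composite of this map with multiplication by $X$ factors through $\cS(R/X^2)\to\cS(\cO_e)$. By Lemma~\ref{lem-first}, the length of $\cS[X^2]/\cS[X]$ is at most some constant $B$.

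Let $Y=X\cdot\cS^\vee$, where $\cS^\vee$ is the Pontryagin dual. Then $Y/XY$ is dual to $\cS[X^2]/\cS[X]$. Fitting ideals commute with base change, so the Fitting ideal of $Y$ over $\cO[X]$ contains a polynomial $f$ with $f(0)=\varpi^B$. Thus
\begin{equation}\label{eq-ann}
Xf(X)\,\cS=0,\qquad f(0)=\varpi^B .
\end{equation}

Let $\mathcal K$ be any set of $B+1$ positive integers. We claim that if $e$ is large and $q\in\mathcal Q_e$, then there is $k\in\mathcal K$ such that $H^1_f(E,V\otimes\xi\zeta^\lambda)=0$ for all $\xi\in\Xi$ and all $\zeta$ of order $p^k$. Since $\mathcal Q_e$ is infinite, the claim shows that the theorem, with $\theta=\zeta^\lambda$, fails for at most $B$ values of $k$.

Suppose the claim fails along a sequence of pairs $(e,q)$ with $e\to\infty$. Passing to a subsequence, we may assume that for each $k\in\mathcal K$ it fails for a fixed root of unity $\zeta_k$ of order $p^k$. Let $P_k$ be the minimal polynomial of $\zeta_k-1$ over $\Phi$, and put $A_k=\cO[X]/(P_k)$.

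The Selmer group is a saturated submodule of $H^1(G,\bT\otimes A_k)$ of positive rank. So it contains an element $y$ which is part of an $\cO$-basis of $H^1(G,\bT\otimes A_k)$ modulo torsion. Multiplication by $Q/P_k$ embeds $A_k/p^e$ in $R$, with cokernel free over $\cO_e$. The induced map on $H^1$ sends $y$ into $\cS$, and its kernel is killed by $p^C$. By \eqref{eq-ann},
\[
p^CXf(X)\,y\in p^eH^1(G,\bT\otimes A_k).
\]
The norm from $A_k$ to $\cO$ of $p^CXf(X)$ is a multiple of this element in $A_k$. By the choice of $y$, the norm is divisible by $p^e$. Hence $f(\zeta_k-1)\to0$ along our sequence.

By compactness, the polynomials $f$ have a limit point $f_\infty\in\cO[[X]]$. It satisfies $f_\infty(0)=\varpi^B$ and is divisible by each $P_k$. These are $B+1$ distinct irreducible distinguished polynomials, so $\varpi^{B+1}$ divides $f_\infty(0)$. This contradiction proves the claim. \qed

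\section{The automorphic side: theta lifts and their deformations}\label{s-auto}

In this section and the next, $K$ is a CM field with maximal totally real subfield $K^+$, and $\Pi$ is a regular algebraic cuspidal representation of $\GL_{2n}(\A_K)$. We write $V=V(\Pi)$ and assume the following.
\begin{itemize}
\item[(a)] $\Pi\cong\Pi^\vee\cong\Pi^c$, and $V$ is absolutely irreducible.
\item[(b)] Every rational prime which ramifies in $K$, or above which $\Pi$ is ramified, splits in some imaginary quadratic subfield of $K$.
\item[(c)] The prime $p$ splits completely in $K$, and $V$ satisfies (P) at every $w\mid p$.
\end{itemize}
By (b), $K$ contains an imaginary quadratic field, $K^+\neq\Q$, and $K/K^+$ is unramified at all finite places.

Put $m=n+1$, and let $G$ be the quasi-split unitary group $\mathrm U(m,m)$ over $K^+$. For each place $v$ of $K^+$ split in $K$, choose a place $w$ above it and identify $G(K_v^+)$ with $\GL_{2m}(K_w)$. Let $\Sigma_p$ be the set of chosen places above $p$. Through $\iota$, it also indexes the real places of $K^+$.

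At a real place, the weight of a holomorphic form on $G$ is a highest weight
\[
(b_1,\dots,b_m;\,-b_m',\dots,-b_1')
\]
of $\mathrm U(m)\times\mathrm U(m)$. We record it by the integers
\[
\kappa_i=i-1-b_i,\qquad\kappa_{2m+1-i}=b_i'-i\qquad(1\leq i\leq m).
\]
Holomorphic discrete series correspond to $\kappa_1<\dots<\kappa_{2m}$. We order the two factors $\mathrm U(m)$ so that in this case the $\kappa_i$ are the Hodge--Tate weights at $w\in\Sigma_p$, in the normalization of weight $-1$.

A \emph{refinement} of a representation of $\GL_d(\Q_p)$ is a tuple $(\phi_1,\dots,\phi_d)$ such that the unramified character $\mu_1\otimes\dots\otimes\mu_d$ with $\mu_i(p)=p^{1/2}\phi_i$ occurs in its normalized Jacquet module. Thus the Steinberg representation of $\GL_2$ has the refinement $(p^{-1},1)$, and the trivial representation $\mathbf 1_2$ has the refinement $(1,p^{-1})$.

\subsection{The theta lift}
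Let $U^p$ be the following level away from $p$. At inert places it is the standard hyperspecial subgroup. At a split place it is the subgroup $K_1(w^{a_w})$ of the theory of newforms \cite{JPSS}, where $a_w$ is the conductor exponent of $\Pi_w$.

\begin{proposition}\label{prop-theta}
Suppose that $L(\frac12,\Pi)=0$. Then there is a cuspidal automorphic representation $\Theta$ of $G$ with the following properties.
\begin{enumerate}
\item $\Theta$ has a nonzero $U^p$-fixed vector, and $\Theta_v\cong\mathbf 1_2\times\Pi_w$ at every split place.
\item $\Theta$ is holomorphic, and its weight at $w\in\Sigma_p$ is
\[
\kappa_w^0=(h_1,\dots,h_n,\,0,\,-1,\,h_{n+1},\dots,h_{2n}),
\]
where the $h_i$ are the weights of $V$ at $w$.
\item At $w\in\Sigma_p$ it has a refinement
\[
\phi^0_w=(\alpha_1,\dots,\alpha_n,\,1,\,p^{-1},\,\alpha_{n+1},\dots,\alpha_{2n}),
\]
where $\alpha_1,\dots,\alpha_n$ are the eigenvalues of $\varphi$ on $D^+$, and the remaining $\alpha_i$ are those on $D/D^+$.
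\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be the unitary group of the standard definite hermitian form on $K^{2n}$. It is unramified at every finite place. By \cite[Th\'eor\`emes 5.4 and 5.9]{Lab}, $\Pi$ descends to an automorphic representation $\sigma$ of $H$. It is spherical at the inert places, satisfies $\sigma_v\cong\Pi_w$ at the split places, and has the infinitesimal character of $\Pi$. Let $\theta_j(\sigma)$ be its global theta lift to $\mathrm U(j,j)$. Both spaces have even dimension, and we use trivial splitting characters.

For $j<n$ we have $\theta_j(\sigma)=0$. Otherwise, by \cite{Min}, the parameter of $\sigma_v$ at a split place would contain $|\cdot|^{n-j-1/2}$, whereas $\sigma_v$ is tempered.

We now apply the Rallis inner product formula (\cite[\S11]{GQT}, \cite{Yam}). Let $j\in\{n,n+1\}$, and suppose that all earlier lifts vanish. Then $\theta_j(\sigma)$ is cuspidal. For factorizable data which are unramified outside a finite set $\Sigma$, the squared norm of the lift of $f\in\sigma$ by a Schwartz function $\phi$ is a nonzero constant times
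\begin{equation}\label{eq-rallis}
L^\Sigma(j-n+\half,\Pi)\prod_{v\in\Sigma}\int_{H(K_v^+)}\langle h\phi_v,\phi_v\rangle\,\overline{\langle hf_v,f_v\rangle}\,dh .
\end{equation}
The local integrals converge absolutely because $\sigma_v$ is tempered.

For $j=n$, the expression \eqref{eq-rallis} vanishes by assumption. So $\theta_n(\sigma)=0$, and the formula applies to $j=n+1$. The value $L^\Sigma(\frac32,\Pi)$ is given by a convergent Euler product and is nonzero. By (b), we may choose the data so that $\Sigma$ contains no finite inert place.

At a split place, the Weil representation is realized on functions on $2n\times2m$ matrices, and $\GL_{2n}$ acts freely and properly on the matrices of full rank. If $\phi_v$ is the characteristic function of a small neighborhood of such a matrix, the local integral is positive.

At a real place $H$ is compact, and $\sigma_v$ has highest weight $(a_1,\dots,a_n,-a_n,\dots,-a_1)$ with $a_i=i-n-1-h_i$. By Kashiwara--Vergne \cite{KV}, $\sigma_v$ occurs in the Weil representation, so the local integral can be made nonzero. Its lift is the holomorphic representation of lowest weight
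\[
(a_1+n,\dots,a_n+n,\,n;\,-n,\,-a_n-n,\dots,-a_1-n).
\]
In our labelling this weight is $\kappa^0_w$.

Thus $\theta_{n+1}(\sigma)$ contains a nonzero cusp form which is spherical at all inert places. Let $\Theta$ be an irreducible summand in which this form has nonzero projection. Then (2) holds. At a split place, \cite{Min} shows that $\Theta_v$ is the Langlands quotient of $|\cdot|^{1/2}\times\Pi_w\times|\cdot|^{-1/2}$, which is the irreducible representation $\mathbf 1_2\times\Pi_w$. Let $P$ be the inducing parabolic subgroup of $\mathbf 1_2\times\Pi_w$. The function supported on $P\cdot K_1(w^{a_w})$ whose value at $1$ is the new vector of $\Pi_w$ is fixed by $K_1(w^{a_w})$. This gives (1).

Finally let $w\in\Sigma_p$. Since $V$ is semistable, $\Pi_w$ is a product of unramified twists of Steinberg representations, one for each Jordan block of $N$. By the geometric lemma, every shuffle of their refinements with $(1,p^{-1})$ is a refinement of $\Theta_v$. The refinement of a block lists its eigenvalues starting from the kernel of $N$. Since $D^+$ is $N$-stable and is a sum of generalized eigenspaces, the eigenvalues belonging to $D^+$ come first in each block. This gives (3).
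\end{proof}

The middle entries $(0,-1)$ of $\kappa_w^0$ are in decreasing order. The same happens for the constant function on a modular curve, which is an ordinary form of weight zero.

\subsection{The family}

\begin{proposition}\label{prop-family}
Suppose that $L(\frac12,\Pi)=0$. There exist an affinoid domain $A$, a point $x$ of $Z=\operatorname{Sp}A$, a continuous pseudocharacter $\mathcal T:G_K\to A$ of dimension $2m$, and continuous characters $\delta_{w,i}:\Q_p^\times\to A^\times$ for $w\in\Sigma_p$ and $1\leq i\leq 2m$, with the following properties.
\begin{enumerate}
\item $\mathcal T_x$ is the trace of $V\oplus\Phi\oplus\Phi(1)$, and $\delta_{w,i,x}=\delta(\kappa_{w,i}^0,\phi_{w,i}^0)$.
\item The weights $\kappa_{w,i}\in A$ of the $\delta_{w,i}$ are algebraically independent over $\Phi$.
\item For $z$ in a Zariski dense set $Z^{\mathrm{cl}}$, $\mathcal T_z$ is the trace of a semisimple representation $r_z$ with $r_z^c\cong r_z^*(1)$. At every $w\nmid p$, the conductor of $r_z$ is at most that of $V$.
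\item For $z\in Z^{\mathrm{cl}}$ and $w\in\Sigma_p$, the representation $r_z$ is crystalline at $w$, with weights $\kappa_{w,1}(z)<\dots<\kappa_{w,2m}(z)$. Moreover $\delta_{w,i,z}=\delta(\kappa_{w,i}(z),\phi_i)$ for some ordering $(\phi_i)$ of its Frobenius eigenvalues.
\end{enumerate}
\end{proposition}

\begin{proof}
The Shimura variety of $\operatorname{Res}_{K^+/\Q}G$ is of abelian type, and the group is split at $p$. We use the theory of Boxer and Pilloni \cite[\S\S1.2--1.4 and \S6]{BP} for the trivial Weyl element, which places no restriction on $p$. The tame level is $U^p$; as usual we take invariants from a neat normal subgroup. We need three facts about locally analytic overconvergent cusp forms of finite slope.
\begin{itemize}
\item[(i)] Holomorphic cusp forms of Iwahori level embed into the overconvergent cusp forms of the same weight. This is restriction of sections, and it does not require the weight to be regular.
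\item[(ii)] The cuspidal cohomology vanishes in positive degree. Consequently, over a sufficiently small polydisc $\mathcal W$ around any weight, the forms of bounded slope are interpolated by a finite projective $\cO(\mathcal W)$-module, compatibly with specialization and with the Hecke operators.
\item[(iii)] If the weight is integral and all gaps $\kappa_{w,i+1}-\kappa_{w,i}$ are large in terms of the slope, then an overconvergent cusp form is classical.
\end{itemize}
The operator attached to $\diag(p,\dots,p,1,\dots,1)$, with $i$ entries $p$, acts on a classical eigenform of weight $\kappa$ and refinement $\phi$ by $\prod_{j\leq i}p^{-\kappa_j}\phi_j$, in the normalization that varies in families. Together with the weight, these operators define characters $\delta_{w,i}$ which specialize to $\delta(\kappa_{w,i},\phi_{w,i})$ on classical forms.

Take $\mathcal W$ centered at $\kappa^0$, and take the slope bound large enough to include $\phi^0$. Consider the $\cO(\mathcal W)$-algebra of endomorphisms of the module in (ii) generated by these operators and by the spherical Hecke operators at almost all split places. It is finite and torsion-free over $\cO(\mathcal W)$. By (i), the pair $(\Theta,\phi^0)$ defines a maximal ideal $x$ of it. Let $A$ be the quotient by a minimal prime contained in $x$. Then $\cO(\mathcal W)\to A$ is finite and injective, which gives (2).

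Let $Z^{\mathrm{cl}}$ be the set of points of integral weight with all gaps sufficiently large. It is Zariski dense. By (iii), each $z\in Z^{\mathrm{cl}}$ comes from a cuspidal representation $\sigma_z$ of $G$ of level $U^p$, in the holomorphic discrete series at infinity. By \cite[Theorem 2.3.3]{ACC}, $\sigma_z$ has a Galois representation $r_z$, which we normalize as in Section~\ref{ss-galois}. It is de Rham with the stated weights. It satisfies local-global compatibility above every prime, including $p$, that splits in an imaginary quadratic subfield of $K$. By (b), all other primes are unramified for $K$ and $\sigma_z$, and $r_z$ is unramified above them.

The valuation of $\phi_i$ differs from $\kappa_{w,i}(z)$ by a bounded amount. Since the gaps are large, no ratio $\phi_i/\phi_j$ equals $p$. So $r_z$ is crystalline, which gives (4).

At a split place away from $p$, the standard module of $\sigma_{z,v}$ has a $K_1(w^{a_w})$-fixed vector. This property is unchanged by unramified twists of the inducing data, and a general such twist is irreducible and generic. So the conductor is at most $a_w$, by \cite{JPSS}. The relation $r_z^c\cong r_z^*(1)$ can be checked at split places. This gives (3).

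The traces of the $r_z$ interpolate to a pseudocharacter $\mathcal T$, by \cite[Proposition 7.1.1]{Che}. Finally, (1) follows from Proposition~\ref{prop-theta}(1) and the Chebotarev theorem.
\end{proof}

For $w\in\Sigma_p$ we put $\delta_{w^c,i}=\delta(-1,p^{-1})\,\delta_{w,2m+1-i}^{-1}$, so that
\begin{equation}\label{eq-conjweights}
\kappa_{w^c,i}=-1-\kappa_{w,2m+1-i}.
\end{equation}
At $w^c$ we take for $D^+$ the annihilator of the space $D^+$ at $w$; it again satisfies (P). By duality, (1) and (4) then hold at every place above $p$, with $\kappa^0$ and $\phi^0$ of the shape given in Proposition~\ref{prop-theta}.

\section{The converse direction}\label{s-converse}

The goal of this section is the following theorem.

\begin{theorem}\label{thm-converse}
Assume \textup{(a)--(c)} and Leopoldt's conjecture for $K$ at $p$. If $L(\frac12,\Pi)=0$, then $H^1_f(K,V)\neq0$.
\end{theorem}

We assume that $L(\frac12,\Pi)=0$ and use the family of Proposition~\ref{prop-family}.

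\subsection{A limit representation}

\begin{proposition}\label{prop-limit}
After enlarging $\Phi$, there is a representation $\rho$ of $G_K$, with composition factors $V$, $\Phi$ and $\Phi(1)$, which has the following properties.
\begin{enumerate}
\item $\rho$ has a quotient $\mathcal E$ which is a nonsplit extension
\[
0\to W\to\mathcal E\to\Phi\to0,\qquad W\in\{V,\Phi(1)\}.
\]
\item For every finite $w\nmid p$, we have $\dim\rho^{I_w}\geq\dim V^{I_w}+2$.
\item For every $w\mid p$, the module $\cD(\rho|_{G_{K_w}})$ has a complete flag of saturated submodules $\Delta_i$ such that $\det\Delta_i$ contains $\cR(\delta_{w,1,x}\cdots\delta_{w,i,x})$ for each $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g$ be a Frobenius element at an unramified place. By purity, $1$ is a simple eigenvalue of $g$ on $V\oplus\Phi\oplus\Phi(1)$.

Replace $A$ by its normalization in a finite extension of its fraction field, $x$ by a point above it, and $Z^{\mathrm{cl}}$ by its preimage. We may then assume that $\mathcal T$ is the trace of a sum $\bigoplus_j\rho_j$ of absolutely irreducible representations over $\operatorname{Frac}A$. Each $\rho_j$ is spanned by a finite $A$-module $M_j$ on which $G_K$ acts continuously; see \cite[Lemma 7.8.11]{BC09}. We may also assume that the eigenvalues of $g$ lie in $A$. Exactly one of them takes the value $1$ at $x$. Say that it occurs in $\rho_1$, with eigenvector $u$. We take $M_1=A[G_K]u$.

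We claim that $\dim\rho_1\geq2$. Otherwise $\rho_1$ is a character $G_K\to A^\times$ which is trivial at $x$. Let $s_w\in A$ be its weight at $w\mid p$. At $z\in Z^{\mathrm{cl}}$ the character is a constituent of $r_z$, so $\prod_i(s_w-\kappa_{w,i})=0$ in the domain $A$. By \eqref{eq-conjweights}, for each $w\in\Sigma_p$ there are indices $i(w)$ and $j(w)$ with
\[
s_w+s_{w^c}=\kappa_{w,i(w)}-\kappa_{w,j(w)}-1 .
\]
For an algebraic Hecke character of a CM field, the left side is independent of $w$. By density the same holds in $A$. The set $\Sigma_p$ has at least two elements, and the $\kappa_{w,i}$ are algebraically independent. So $i(w)=j(w)$ and $s_w+s_{w^c}=-1$. This is false at $x$, which proves the claim.

There is a dense Zariski open set $Z^\circ\subset Z$ over which each $M_j$ is locally free with absolutely irreducible fibers. Choosing generators of the $M_j$ gives a map from $Z^\circ$ to a product of Grassmannians. Let $Z'$ be the closure of its graph. Then $Z'\to Z$ is proper and is an isomorphism over $Z^\circ$. On $Z'$, the quotient $M_j'$ of the pullback of $M_j$ by its torsion is locally free. Let $x'$ be a point above $x$, and let $\rho$ be the fiber of $M'=\bigoplus_jM_j'$ at $x'$. Its trace is $\mathcal T_x$.

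The fiber of $M_1'$ at $x'$ has dimension at least $2$, and it is generated by the image of $u$, which is fixed by $g$. So its only irreducible quotient is $\Phi$. Any quotient of length two satisfies (1).

For (2) and (3) we use the following remark. A Zariski closed subset of $Z'$ containing $Z^{\mathrm{cl}}\cap Z^\circ$ maps onto $Z$, by properness. It therefore contains $Z^\circ$, and so equals $Z'$. At $z\in Z^{\mathrm{cl}}\cap Z^\circ$, the fiber of $M'$ is $r_z$.

Let $w\nmid p$. Wild inertia at $w$ acts through a finite group, so its character is constant on $Z'$. Hence $r_z$ and $V$ have the same Swan conductor. The bound on the conductor of $r_z$ then says that $\dim r_z^{I_w}\geq\dim V^{I_w}+2$. This is a closed condition, so (2) holds.

Let $w\mid p$, and let $\cD$ be the family of $(\varphi,\Gamma)$-modules attached to $M'$ at $w$. Consider the set of points $z\in Z'$ at which there are nonzero maps
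\[
e_i:\cR(\delta_{w,1,z}\cdots\delta_{w,i,z})\to\textstyle\bigwedge^i\cD_z\qquad(1\leq i\leq 2m)
\]
satisfying the Pl\"ucker relations of a complete flag. This set is Zariski closed; the argument is a variant of \cite[\S6.3]{KPX}. Indeed, by \cite[\S4.4]{KPX}, the cohomology of $\bigwedge^i\cD\otimes\cR(\delta_{w,1}\cdots\delta_{w,i})^{-1}$ is computed locally on $Z'$, and after any base change, by a complex $C_i^0\to C_i^1\to C_i^2$ of finite projective modules. The tuples of lines spanned by the $e_i$ thus form a closed subspace of $\prod_i\mathbb P(C_i^0)$, and its image in $Z'$ is closed.

This set contains $Z^{\mathrm{cl}}\cap Z^\circ$. To see this, take a $\varphi$-stable flag in $D_{\mathrm{cris}}(r_z)$ with eigenvalues in the order $\phi_1,\dots,\phi_{2m}$. The determinant of the $i$-th corresponding submodule is $\cR(\delta(\kappa,\phi_1\cdots\phi_i))$, where $\kappa$ is a sum of $i$ distinct weights. Since $\kappa\geq\kappa_{w,1}(z)+\dots+\kappa_{w,i}(z)$, it contains $\cR(\delta_{w,1,z}\cdots\delta_{w,i,z})$.

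So maps $e_i$ exist at $x'$. They define a $(\varphi,\Gamma)$-stable flag over the fraction field of $\cR$. Intersecting it with $\cD_{x'}$ gives (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm-converse}}
Let $[\mathcal E]\in H^1(K,W)$ be the nonzero class given by Proposition~\ref{prop-limit}. We determine its localizations.

Let $w\nmid p$. Taking invariants is left exact, so part (2) forces $\dim\mathcal E^{I_w}=\dim W^{I_w}+1$. Thus $[\mathcal E]$ is unramified at $w$.

Let $w\mid p$, and let $\Delta=\Delta_{n+1}$ be given by part (3). Since $\kappa^0_{w,n+1}=0$, part (3) and \eqref{eq-degree} give
\begin{equation}\label{eq-lower}
h(\Delta)\geq h_1+\dots+h_n .
\end{equation}
Part (3) also shows that $\Delta[1/t]$ is a successive extension of modules of rank one with Frobenius eigenvalues $\alpha_1,\dots,\alpha_n,1$.

Take the composition series of $\rho$ whose top two factors form $\mathcal E$. It induces a filtration of $\Delta$, with graded pieces
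\[
\Delta_V\subset\cD(V),\qquad\Delta_\Phi\subset\cD(\Phi)=\cR,\qquad\Delta_{\Phi(1)}\subset\cD(\Phi(1)).
\]
By (P), the four sets $\{\alpha_1,\dots,\alpha_n\}$, $\{\alpha_{n+1},\dots,\alpha_{2n}\}$, $\{1\}$ and $\{p^{-1}\}$ are disjoint. Comparing Jordan--H\"older factors after inverting $t$, we find that $\Delta_{\Phi(1)}=0$, that $\Delta_\Phi$ has rank one, and that the saturation of $\Delta_V$ is $\cD^+$. By \eqref{eq-degree},
\[
h(\Delta)=h(\Delta_V)+h(\Delta_\Phi)\leq(h_1+\dots+h_n)+0 .
\]
By \eqref{eq-lower} equality holds, so $\Delta_\Phi=\cR$ and $\Delta_V=\cD^+$. The image of $\Delta$ in $\cD(\mathcal E)$ is therefore an extension of $\cR$ by $\Delta_W$. This means that the localization of $[\mathcal E]$ at $w$ comes from $H^1(\Delta_W)$.

Suppose that $W=\Phi(1)$. Then $[\mathcal E]$ is unramified away from $p$ and trivial at all places above $p$. By Kummer theory, it is a nonzero element of the kernel of
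\[
\cO_K^\times\otimes_\Z\Phi\to\prod_{w\mid p}H^1(K_w,\Phi(1)).
\]
This contradicts Leopoldt's conjecture. Hence $W=V$, and \eqref{eq-panch} shows that $[\mathcal E]$ is a nonzero element of $H^1_f(K,V)$. \qed

\section{Global arguments}\label{s-global}

We return to the notation of the introduction.

\subsection{Proof of Theorem~\ref{thm-main}}
By Lemma~\ref{lem-lambda}, there is a ring class character $\xi_0$ of order $4$ which is trivial above $2\infty$ and ramified only at split places. Let $\mathcal P$ consist of $2$, the primes ramified in $E/\Q$, and the primes above which $\pi$ or $\xi_0$ is ramified. Let $N_0$ be $8$ times their product. Choose distinct primes $\ell_1,\ell_2,\ell_3$ such that
\[
\ell_i\equiv-1\pmod{N_0},\qquad \ell_i\text{ splits completely in }E,\qquad
\Big(\frac{\ell_1}{\ell_2}\Big)=\Big(\frac{\ell_2}{\ell_3}\Big)=\Big(\frac{\ell_3}{\ell_1}\Big)=1 .
\]
The first two conditions are compatible because $E$ is totally real: both hold when Frobenius is a complex conjugation in the Galois closure of $E(\mu_{N_0})$. The last one imposes on each $\ell_i$ a congruence modulo the earlier ones. So the primes exist by the Chebotarev theorem.

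Let $K_0=\Q(\sqrt{-\ell_1},\sqrt{-\ell_2},\sqrt{-\ell_3})$. The primes in $\mathcal P$ split completely in $K_0$, and each $\ell_i$ splits in an imaginary quadratic subfield of $K_0$. Each character $\nu$ of $\Gal(K_0/\Q)$ has order at most $2$, so it restricts to a ring class character of $E$. This restriction is ramified only at split places.

Apply Theorem~\ref{thm-selmer} with $\Xi=\{\nu\xi_0\}_\nu$ and $L=EK_0$. For every large $k$ we obtain infinitely many pairs $(q,\theta)$. For each of them, $\chi=\xi_0\theta$ has order $2^k$, and different primes $q$ give different characters. For odd $j$ we have $\xi_0^j=\xi_0^{\pm1}$, and inverting a ring class character does not change the Selmer group. Hence
\begin{equation}\label{eq-allodd}
H^1_f(E,V\otimes\nu\chi^j)=0\qquad\text{for all $\nu$ and all odd $j$.}
\end{equation}

Let $K$ be the compositum of $K_0$ with the totally real extension of $E$ cut out by $\chi^2$. It is a CM field, abelian over $E$, and the characters of $\Gal(K/E)$ are the $\nu\chi^{2i}$. The base change $\pi_K$ exists by \cite{AC}, and it is cuspidal by (H2). The restriction $\chi_K$ has order at most $2$ and comes from $K^+$. So $\Pi=\pi_K\otimes\chi_K$ satisfies (a).

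The primes which ramify in $K$ or for $\Pi$ are among those in $\mathcal P$, the $\ell_i$, and the prime below $q$. The last one splits in $K_0$, because $q$ has degree one and splits in $EK_0$. This gives (b). The prime $2$ splits completely in $E$ and in $K_0$, and $\chi$ is trivial above $2$. So (c) follows from (H3). Leopoldt's conjecture holds for $K$ because it holds for $K^+$.

By Shapiro's lemma and \eqref{eq-allodd}, we have $H^1_f(K,V(\Pi))=0$. Theorem~\ref{thm-converse} now gives
\[
0\neq L(\half,\Pi)=\prod_{\psi}L(\half,\pi_E\otimes\chi\psi),
\]
where $\psi$ runs over the characters of $\Gal(K/E)$. Each factor is the value of an entire function. In particular $L(\frac12,\pi_E\otimes\chi)\neq0$. \qed

\subsection{Proof of Corollary~\ref{cor-sym}}
The representation $\pi=\Sym^{2n-1}f$ is cuspidal by Newton and Thorne \cite{NT}. It is self-dual and regular algebraic, and it satisfies (H1). It satisfies (H2) by Ribet's open image theorem \cite{Rib}. It remains to check (P) at $2$.

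Let $k_f$ be the weight of $f$ and let $V_f$ be its Galois representation of weight $-1$, so that $V=(\Sym^{2n-1}V_f)(1-n)$. Let $\alpha,\alpha'$ be the eigenvalues of $\varphi$ on $D_{\mathrm{cris}}(V_f)$. Then
\[
2+\alpha/\alpha'+\alpha'/\alpha=a_2(f)^2/2^{k_f-1}.
\]
If $\alpha/\alpha'$ were a root of unity of odd order, this rational number would equal $1$ or $4$. That is impossible because $k_f-1$ is odd. In particular $\alpha\neq\alpha'$. Let $x$ and $y$ be eigenvectors, and let $u$ span the Hodge line.

We identify $D$ with the space of forms of degree $2n-1$ in $x$ and $y$. Then $\Fil^0D$ consists of the multiples of $u^n$. By purity, $1$ is not an eigenvalue of $\varphi$.

Suppose first that $u$ is an eigenvector, say $u=y$. By weak admissibility, $\alpha$ and $\alpha'$ have different valuations. So $\varphi$ has distinct eigenvalues on $D$, and (P) holds.

Otherwise, let $D^+$ be the $n$-dimensional space of forms which are even in $x$. It is a sum of eigenspaces, since no odd power of $\alpha/\alpha'$ equals $1$. If an element of $D^+$ is divisible by $u(x,y)^n$, then it is also divisible by $u(-x,y)^n$, and so it vanishes for degree reasons. Hence $D=D^+\oplus\Fil^0D$. \qed

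\subsection{Proof of Corollary~\ref{cor-period}}
We use the criteria of Friedberg--Jacquet and Flicker, recalled in \cite[\S4.3]{XY}. Since $\chi$ is a ring class character, they take the following form. The first period is nonzero if $L(\frac12,\pi_E\otimes\chi)\neq0$ and
\[
L(s,\pi_E,\wedge^2)=L(s,\pi,\wedge^2)\,L(s,\pi,\wedge^2\otimes\eta)
\]
has a pole at $s=1$. The second is nonzero if
\[
L(s,\pi_E,\mathrm{As}^-)=L(s,\pi,\wedge^2)\,L(s,\pi,\Sym^2\otimes\eta)
\]
has a pole at $s=1$.

At a real place, the parameter of $\pi$ is a sum of distinct irreducible symplectic representations, so it is not orthogonal. By \cite[Theorems 1.4.2 and 1.5.3]{Art}, $L(s,\pi,\wedge^2)$ has a pole at $s=1$. The other two factors do not vanish there \cite{Sha}. \qed

\appendix

\section{Parity of Selmer groups}\label{app}

In this appendix $E/F$ is any quadratic extension of number fields. We let $V$ be a $2$-adic representation of $G_F$ of dimension $2n$, unramified almost everywhere and de Rham above $2$, with a nondegenerate alternating pairing into $\Phi(1)$. We assume that no open subgroup of $G_F$ fixes a nonzero vector of $V$.

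\begin{theorem}\label{thm-parity}
Suppose that the archimedean places, the places above $2$, and the places where $V$ is ramified all split in $E$. Let $\chi$ be a ring class character of $2$-power order which is unramified at the nonsplit places. Then $\dim H^1_f(E,V\otimes\chi)$ is even.
\end{theorem}

After enlarging $\Phi$, the space $V$ contains a stable self-dual lattice $T$. Indeed, let $T_0$ be maximal among the stable lattices contained in their duals. Then $\varpi T_0^*\subset T_0$, and $T_0+\sqrt\varpi\,T_0^*$ is self-dual over $\cO[\sqrt\varpi]$.

Put $\overline T=T/\varpi$ and $\bT=T\otimes\Ind\chi$. Let $\bV=\bT[1/2]$ and $\bW=\bV/\bT$. We set $H^1_f(F_v,\bV)=0$ at archimedean places, and we let $H^1_f(F_v,\bT)$ be the preimage of $H^1_f(F_v,\bV)$. Its images define local conditions for the modules $\bT/\varpi^a$. These conditions are their own orthogonal complements under the form $\omega$ of \eqref{eq-forms}.

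\subsection{A theta group}
Let $\cH$ be the set $\bT\times\cO(1)$, with the group law
\[
(y,z)(y',z')=(y+y',\,z+z'+b(y,y')).
\]
Its commutator pairing is $\omega$. For $g\notin G_E$ we have $b(gy,gy')=-g\,b(y',y)$. It follows that $G_F$ acts on $\cH$ by group automorphisms through
\[
g(y,z)=\begin{cases}(gy,\,gz)&\text{if }g\in G_E,\\ (gy,\,g(z-b(y,y)))&\text{if }g\notin G_E.\end{cases}
\]
The same formulas define a group $\cH/\varpi^a$.

\begin{lemma}\label{lem-lift}
Every class in $H^1_f(F_v,\bT)$ lifts to $H^1(F_v,\cH)$.
\end{lemma}

\begin{proof}
The obstruction lies in $H^2(F_v,\cO(1))$. This group is zero if $v$ is archimedean. If $v$ is finite it equals $\cO$, so restriction to $E_w$ is injective for $w\mid v$. Over $E_w$ the obstruction is the cup product of the two components of the class. These lie in $H^1_f(E_w,T\otimes\chi)$ and $H^1_f(E_w,T\otimes\chi^{-1})$, which are orthogonal.
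\end{proof}

Let $M=\bT/\varpi^a$, and let $M_1\subset M$ be a submodule with $M_1=M_1^\perp$. Put $M_2=M/M_1$. We give $M_1$ the preimages of the local conditions of $M$, and $M_2$ their images. Then $\omega$ identifies $M_2$, with its local conditions, with the dual of $M_1$.

\begin{lemma}\label{lem-alt}
Suppose that there is a $G_F$-equivariant homomorphism $M_1\to\cH/\varpi^a$ lifting the inclusion $M_1\subset M$. Then the cokernel of $\Sel(M)\to\Sel(M_2)$ carries a perfect alternating pairing. In particular, it is a direct sum of an even number of nonzero cyclic $\cO$-modules.
\end{lemma}

\begin{proof}
We use the Cassels--Tate pairing of the sequence $0\to M_1\to M\to M_2\to0$, in the form given by Morgan and Smith \cite{MS}. Taking coefficients in $(\Phi/\cO)(1)$, it is an $\cO$-bilinear pairing on $\Sel(M_2)$ with values in $\Phi/\cO$. Its left and right kernels both equal the image of $\Sel(M)$. So it suffices to show that every class pairs to zero with itself.

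For a cocycle $c$, the self-pairing is computed as follows. Lift $c$ to a cochain $\tilde c$ with values in $M$, so that $d\tilde c$ has values in $M_1$. Choose a $2$-cochain $\epsilon$ with $d\epsilon=-c\cup d\tilde c$. At each place $v$, lift $c$ to a cocycle $c_v$ in the local condition for $M$. The pairing is, up to sign,
\begin{equation}\label{eq-CT}
\sum_v\inv_v\big(\epsilon-c\cup(\tilde c-c_v)\big).
\end{equation}

By hypothesis, the preimage of $M_1$ in $\cH/\varpi^a$ is the Galois module $\mathcal A=M_1\oplus(\cO/\varpi^a)(1)$. Conjugation by an element above $y\in M_2$ sends $(y',z)\in\mathcal A$ to $(y',z+\omega(y,y'))$. Lift $\tilde c$ to a cochain $h$ with values in $\cH/\varpi^a$, and put
\[
f(g,g')=h(g)\cdot gh(g')\cdot h(gg')^{-1}\in\mathcal A .
\]
Its first component is $d\tilde c$. Let $\epsilon$ be its second component. Associativity gives
\[
h(g)\cdot gf(g',g'')\cdot h(g)^{-1}\cdot f(g,g'g'')=f(g,g')\,f(gg',g''),
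\]
and the second component of this identity is $d\epsilon=-c\cup d\tilde c$. So we may use this $\epsilon$ in \eqref{eq-CT}.

By Lemma~\ref{lem-lift}, we may choose $c_v$ to be the image of a cocycle $h_v$ with values in $\cH/\varpi^a$. On $G_{F_v}$ write $h=(\tilde c-c_v,z_v)\cdot h_v$, where the first factor lies in $\mathcal A$. Substituting in the definition of $f$ gives
\[
\epsilon=dz_v+c\cup(\tilde c-c_v).
\]
Hence every term of \eqref{eq-CT} is zero.
\end{proof}

\subsection{The case of an invariant quadratic form}
The cyclotomic character is trivial modulo $\varpi$, so the pairing on $\overline T$ is $G_F$-invariant. We first prove Theorem~\ref{thm-parity} when it is the polar form of a $G_F$-invariant quadratic form $q_0$. Let $r$ be the dimension in the theorem. We write $h^0$ for $\dim H^0$.

The Selmer group $\Sel(\bW)$ has corank $r$, the group $H^0(F,\bW)$ is finite, and there are exact sequences
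\begin{equation}\label{eq-kummer}
0\to H^0(F,\bW)/\varpi^a\to\Sel(\bT/\varpi^a)\to\Sel(\bW)[\varpi^a]\to0 .
\end{equation}
Apply Lemma~\ref{lem-alt} to $M=\bT/\varpi^{2a}$ and $M_1=\varpi^aM$. The form $b$ vanishes on $M_1$, so $y\mapsto(y,0)$ is a lifting. For large $a$, \eqref{eq-kummer} identifies the cokernel with the quotient of $\Sel(\bW)$ by its divisible part. So $r\equiv\dim\Sel(\bW)[\varpi]$ modulo $2$. Using \eqref{eq-kummer} with $a=1$, we get
\begin{equation}\label{eq-par1}
r\equiv\dim\Sel(\bT/\varpi)-h^0(F,\bT/\varpi)\pmod 2 .
\end{equation}

Next take $M=\bT/\varpi$. Since $\chi$ is trivial modulo $\varpi$, the diagonal $M_1=\{(y,y)\}\cong\overline T$ is a submodule, and $M_1=M_1^\perp$. The map $(y,y)\mapsto((y,y),q_0(y))$ is an equivariant homomorphism to $\cH/\varpi$. By Lemma~\ref{lem-alt}, the last map in the exact sequence
\[
0\to H^0(M_1)\to H^0(M)\to H^0(M_2)\to\Sel(M_1)\to\Sel(M)\to\Sel(M_2)
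\]
has a cokernel of even dimension. Together with \eqref{eq-par1}, this shows that $r$ has the parity of
\[
\big(\dim\Sel(M_1)-h^0(F,M_1)\big)-\big(\dim\Sel(M_2)-h^0(F,M_2)\big).
\]
Let $L_v\subset H^1(F_v,\overline T)$ be the local condition for $M_1$. By the Greenberg--Wiles formula \cite[8.7.9]{NSW},
\begin{equation}\label{eq-par2}
r\equiv\sum_v\big(\dim L_v-h^0(F_v,\overline T)\big)\pmod2 .
\end{equation}
We evaluate the terms separately at split and nonsplit places.

Suppose that $v$ splits, and let $w\mid v$. Then $L_v=B_v\cap B_v^\perp$, where $B_v$ is the image of $H^1_f(F_v,T\otimes\chi_w)$ in $H^1(F_v,\overline T)$. The local pairing on $H^1(F_v,\overline T)$ is alternating, because $c\cup c=d(q_0\circ c)$ for every cocycle $c$. So $\dim L_v\equiv\dim B_v$ modulo $2$. The torsion of $H^1(F_v,T\otimes\chi_w)$ has $h^0(F_v,\overline T)-h^0(F_v,V\otimes\chi_w)$ cyclic summands, and therefore
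\[
\dim B_v-h^0(F_v,\overline T)=\dim H^1_f(F_v,V\otimes\chi_w)-h^0(F_v,V\otimes\chi_w).
\]
The right side equals $n[F_v:\Q_2]$ if $v\mid2$, equals $-n[F_v:\mathbb R]$ if $v\mid\infty$, and vanishes otherwise. All places above $2\infty$ split, so these numbers add up to zero.

Suppose that $v$ does not split. Then $v$ is finite and odd, and $T\otimes\chi$ is unramified at the place $w$ above it. The map $H^1(F_v,M_1)\to H^1(F_v,M)=H^1(E_w,\overline T)$ is restriction. So $L_v$ consists of the classes which become unramified over $E_w$. If $v$ is inert, these are the unramified classes, and the term in \eqref{eq-par2} is zero. If $v$ is ramified in $E$, then every class becomes unramified, since $\overline T$ is unramified and killed by $2$. In this case the term is
\[
\dim H^1(F_v,\overline T)-h^0(F_v,\overline T)=h^0(F_v,\overline T).
\]

On the orthogonal group of $q_0$, the function $g\mapsto(-1)^{\dim\ker(g-1)}$ is a homomorphism, given by the Dickson invariant. It defines a character $\psi$ of $G_F$ of order at most $2$, which is unramified at the nonsplit places. We have shown that
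\[
(-1)^r=\prod_{v\text{ ramified in }E}\psi(\mathrm{Frob}_v)=\prod_v(\psi,\eta)_v ,
\]
where $(\,,)_v$ is the Hilbert symbol. The product equals $1$ by the reciprocity law.

\subsection{The general case}
Let $F'$ be the fixed field of a Sylow $2$-subgroup of the image of $G_F$ in $\GL(\overline T)$. Its degree over $F$ is odd, and it is unramified wherever $V$ is. Write $\Ind_{F'}^F\Z_2=\Z_2\oplus\Lambda$, where $\Lambda$ consists of the vectors whose coordinates have sum zero. Then
\[
\dim H^1_f(EF',V\otimes\chi)=\dim H^1_f(E,V\otimes\chi)+\dim H^1_f(E,V\otimes\Lambda\otimes\chi).
\]
We show that the first and last dimensions are even. The hypotheses of the theorem hold for $(EF'/F',V)$ and for $(E/F,V\otimes\Lambda)$. So in each case it suffices to find a self-dual lattice whose reduction has an invariant quadratic form.

Over $F'$, the Galois group acts on $\overline T$ through a $2$-group. So $T$ has a symplectic basis $e_1,\dots,e_{2n}$, with $e_i$ paired with $e_{2n+1-i}$, in which the action is unipotent upper triangular modulo $\varpi$. Enlarge $\Phi$ to contain an element $u$ with $u^{4n}=\varpi$. The vectors $u^{2i-2n-1}e_i$ span a self-dual lattice. Passing to this basis multiplies the $(i,j)$ matrix entry by $u^{2(j-i)}$, so all off-diagonal entries now have positive valuation. Thus the lattice is stable and its reduction is a trivial Galois module. Any quadratic form with the given polar form is invariant.

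The standard symmetric form on $\Lambda$ is perfect because $[F':F]$ is odd, and it is alternating modulo $2$. So $T\otimes\Lambda$ is self-dual, and its reduction is a tensor product of two alternating spaces in characteristic $2$. Such a product has a unique quadratic form which has the given polar form and vanishes on pure tensors, namely
\[
\sum_ie_i\otimes y_i\longmapsto\sum_{i<j}\langle e_i,e_j\rangle\,(y_i,y_j).
\]
By uniqueness it is invariant. This completes the proof of Theorem~\ref{thm-parity}. \qed

\end{document}
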